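# The gerby Gopakumar–Mariño–Vafa formula for non-abelian groups, and the quantum McKay correspondence in type E

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ross and Zong evaluated the one-leg Gromov–Witten vertex of $[\mathbb C^2/\mathbb Z_n]\times\mathbb C$. We evaluate it in terms of Schur functions for every non-abelian finite subgroup $\Gamma\subset SL_2(\mathbb C)$. The main step is a uniform proof of the crepant resolution conjecture for $[\mathbb C^2/\Gamma]$ in all genera, including types $E_6,E_7,E_8$. We deduce the all-genus crepant resolution conjecture for the local Calabi–Yau $\Gamma$-gerbe over $\mathbb P^1$.

## 1. Introduction

### Previous results

Ross and Zong [RZ1] computed the one-leg vertex with isotropy $\mathbb Z_n$, proved the GW/DT correspondence for local $\mathbb Z_n$-gerbes over $\mathbb P^1$, and asked about non-cyclic groups. Their formula was extended to two legs in [RZ2] and to three legs by Ross [Ro]. Zhou and Zong [ZZ] treated the relative theory of $[\mathbb C^2/\mathbb Z_n]\times\mathbb P^1$.

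For non-abelian $\Gamma$, Bryan and Gholampour [BG] computed the quantum cohomology of the minimal resolution of $\mathbb C^2/\Gamma$ and conjectured its relation to the orbifold theory. In type D, Hu [Hu] proved this in genus zero. Brini and Ma [BM] proved it in all genera and deduced a degree-zero GW/DT correspondence. Fang, Lan and Ma [FLM] gave a topological recursion in type D. Li and Perroni [LP] treat the cohomological conjecture for ADE orbifolds, which concerns the ring at a single point.

To my knowledge, the conjecture of [BG] was open in type E even in genus zero. Theorem 2 below settles it in all genera. Theorems 1 and 3 are new in both types D and E.

### Notation

Write $i=\sqrt{-1}$. Let $\Gamma\subset SL(V)$, $V=\mathbb C^2$, be non-abelian of order $N$. Then $-1\in\Gamma$ and $4\mid N$. A conjugacy class $C$ has centralizer order $\zeta_C$ and eigenvalues $e^{\pm2\pi i\theta_C}$, where $0\le\theta_C\le\frac12$. For a virtual representation $\alpha$ and a vector $v=(v_C)$ put
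$$[\alpha,v]=\sum_C 2\sin(\pi\theta_C)\,\chi_\alpha(C)\,v_C/\zeta_C .$$

Exactly three orbits of lines in $V$ have stabilizer larger than $\{\pm1\}$. Choose a line in each. Its stabilizer $H_k$ ($k=1,2,3$) is cyclic of order $2a_k$ and acts on it by a character $\xi_k$. One has $\sum 1/a_k=1+4/N$. Put
$$\alpha_0=\text{the trivial representation},\qquad \alpha_{kj}=\operatorname{Ind}_{H_k}^\Gamma(\xi_k^{-2j}+\xi_k^{1-2j})\quad(1\le j<a_k).\tag{1}$$

Let $T=\mathbb C^*$ scale $V$ with weight $t$, and let $X=[V/\Gamma]$. For $C\neq1$ let $e_C$ be the class of the twisted sector $C$, and put $e=e_1=t\cdot1$. The Poincaré pairing is $\eta(e_C,e_{C'})=\delta_{C',C^{-1}}/\zeta_C$.

### The vertex

Only scalars commute with $\Gamma$, so up to scale the Calabi–Yau weights on $X\times\mathbb C$ are $(-\frac12,-\frac12,1)$. Let $\langle\cdots\rangle_g$ denote the resulting cubic Hurwitz–Hodge integrals. They are integrals over $\overline{\mathcal M}_{g,\bullet}(B\Gamma)$ against $\Lambda(1)\,e_T(-R\pi_*V)$ at $t=-\frac12$, where $\Lambda(w)=w^g-\lambda_1w^{g-1}+\cdots$. The usual unstable terms are
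$$\Big\langle \frac a{z-\psi}\Big\rangle_0=z\,\eta(a,1),\qquad\Big\langle \frac a{z-\psi},b\Big\rangle_0=\eta(a,b),\qquad\Big\langle \frac a{z_1-\psi},\frac b{z_2-\psi}\Big\rangle_0=\frac{\eta(a,b)}{z_1+z_2}.$$
With $x=\sum_{C\ne1}x_Ce_C$, define
$$\mathcal V=\exp\sum_{g,m\ge0,\ n\ge1}\frac{u^{2g-2+n}}{n!\,m!}\Big\langle\Big(\sum_{d,C}\frac{p_{d,C}D_d(C)\,e_C}{1/d-\psi}\Big)^{n},x^m\Big\rangle_g,\qquad D_d(C)=\frac{\prod_{l=0}^{d-1}(\theta_C-\frac d2+l)}{d\cdot d!}.$$
For cyclic groups this is the vertex of [RZ1] at framing $-\frac12$, up to the signs of the variables $p_{d,C}$.

### The Schur function side

Put $q=e^{iu}$ and $\varrho=(\frac12,\frac32,\dots)$. Let $c(\nu)$ be the sum of the contents of a partition $\nu$. Take variables $Q_0$ and $Q_{kj}$ ($1\le j<a_k$), and put $y_{kj}=Q_{k1}\cdots Q_{kj}$, with $y_{k0}=1$. The product
$$G(Q;\mu,\nu)=\prod_{l,m\ge1}\frac{1-Qq^{l+m-1}}{1-Qq^{l+m-1-\mu_l-\nu_m}}$$
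is finite after cancellation. For a collection of partitions $\nu=(\nu_{kj})$, $0\le j<a_k$, let $X_k$ be the union of the alphabets $y_{kj}\,q^{\varrho-\nu_{kj}}$ over $j$. Define
$$P_{k,\nu}=\prod_j q^{-jc(\nu_{kj})}s_{\nu_{kj}}(q^\varrho)\prod_{j<j'}G\Big(\frac{y_{kj'}}{y_{kj}};\nu_{kj}^t,\nu_{kj'}\Big),\qquad Z_\nu=\sum_\lambda Q_0^{|\lambda|}\frac{s_\lambda(X_1)s_\lambda(X_2)s_\lambda(X_3)}{s_\lambda(q^\varrho)}.$$

Let $\tilde p_d=(p_{d,(-1)^dC})_C$. Choose any linear forms $b_d^{kj}$ in $\tilde p_d$ satisfying
$$\sum_k b_d^{k0}=[\alpha_0,\tilde p_d],\qquad b_d^{kj}-b_d^{k,j-1}=[\alpha_{kj},\tilde p_d].$$
Define power sums
$$p^{kj}_d=-i^{d^2}\Big((-1)^je^{ix_{-1}/2}\prod_{l=1}^jQ_{kl}^{\,l}\Big)^d\,b_d^{kj}.\tag{2}$$

**Theorem 1.** *We have*
$$\mathcal V=\sum_\nu\frac{Z_\nu}{Z_\emptyset}\prod_{k=1}^3\Big(P_{k,\nu}\prod_{j=0}^{a_k-1} s_{\nu_{kj}}(p^{kj})\Big)$$
*under the substitution*
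$$Q_0=e^{2\pi i/N+i[\alpha_0,x]},\qquad Q_{kj}=e^{2\pi i/a_k+i[\alpha_{kj},x]}.$$
*More precisely, the coefficient of each monomial in $u$ and $p$ on the right is a power of $e^{ix_{-1}/2}$ times the Taylor series of a rational function of $Q$. This function is regular at the point given by $x=0$, and the substitution is made in it.*

### Crepant resolutions

Let $Y$ be the minimal resolution of $V/\Gamma$. By McKay, $R(\Gamma)/\mathbb Z\cdot\mathrm{reg}$ is the lattice of a root system $\Delta$. Identify it with $H_2(Y,\mathbb Z)$ by matching the exceptional curves with a base of $\Delta$, respecting the Dynkin diagram. The nontrivial irreducible representations form one base, and we show below that (1) is another.

Let $\Omega^Y_{g,n}$ be the $T$-equivariant Gromov–Witten classes of $Y$ on $\overline{\mathcal M}_{g,n}$, summed over curve classes with weights $Q^\beta$. Let $\Omega^X_{g,n}$ be those of $X$, shifted by $x$.

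**Theorem 2.** *For every choice of base and all stable $(g,n)$, the class $\Omega^Y_{g,n}$ is a rational function of $Q$, regular at $Q^\alpha=e^{2\pi i\dim\alpha/N}$. It equals $\Omega^X_{g,n}$ under*
$$Q^\alpha=e^{2\pi i\dim\alpha/N+i[\alpha,x]}.$$
*Here $1\mapsto1$, and for $C\ne1$ the class $e_C$ is sent to the combination of exceptional curves with intersection numbers*
$$\alpha\cdot e_C=2i\sin(\pi\theta_C)\chi_\alpha(C)/\zeta_C.\tag{3}$$

Let $\mathcal X=[\operatorname{Tot}(V\otimes\mathcal O_{\mathbb P^1}(-1))/\Gamma]$. This is the only local Calabi–Yau $\Gamma$-gerbe over $\mathbb P^1$ with transverse model $X$. Indeed, the structure group $N_{GL(V)}(\Gamma)/\Gamma$ has identity component $\mathbb C^*/\{\pm1\}$, and the Calabi–Yau condition fixes the degree.

Its crepant resolution $\mathcal Y$ is a $Y$-bundle over $\mathbb P^1$. A combination $\tau$ of exceptional curves in $Y$ sweeps out a divisor class $\hat\tau$ on $\mathcal Y$. Write $Q^\alpha=e^{\alpha\cdot\tau}$. Let $\mathcal F_{g,d}(x)$ be the genus $g$, degree $d$ potential of $\mathcal X$.

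**Theorem 3.** *For $g\ge0$ and $d\ge1$, the series $\sum_\beta N_{g,\beta}(\mathcal Y)e^{\hat\tau\cdot\beta}$, taken over classes of degree $d$ over $\mathbb P^1$, is a rational function of $Q$. It is regular at the point of Theorem 2, and becomes $\mathcal F_{g,d}(x)$ under the same substitution. Moreover*
$$\exp\sum_{g,d}\mathcal F_{g,d}u^{2g-2}v^d=\sum_\mu v^{|\mu|}\zeta_\mu\,\mathcal V_\mu\mathcal V_{\mu^{-1}}.$$
*Here $\mu$ runs over the conjugacy classes of the groups $\Gamma\wr S_d$, $\zeta_\mu$ is the centralizer order, and $\mathcal V_\mu$ is the coefficient of $p_\mu$ in $\mathcal V$.*

Section 7 deduces the orbifold GW/DT correspondence for these curve classes when the gerbe lies in a projective Calabi–Yau orbifold. For the non-compact $\mathcal X$ itself, that last step needs a quasi-projective version of the DT crepant resolution theorem of [BCR]. I do not prove that version here.

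**Sources of ideas.** Comparing $R$-matrices is the strategy of [BrCR, BM]. We replace their mirror periods by the shift operators of [BMO, Ir]. The shape of $Z_\nu$ is that of the ruled vertex [DFS] and of the trivalent gluing proposed in physics by Hayashi and Ohmori [HO].

## 2. Standard facts

Put $\hbar=2t$. The exceptional locus of $Y$ consists of a central curve $E_0$ and three chains $E_{k1},\dots,E_{k,a_k-1}$. The $T$-fixed locus consists of $E_0$, with normal weight $\hbar$, and the outer fixed point $o_{kj}$ of each $E_{kj}$, with weights $(-j\hbar,(j+1)\hbar)$.

Let $\mathfrak h$ be the span of the equivariant classes of the exceptional curves, and let $A=H^2_T(Y)=\mathbb Ce\oplus\mathfrak h$. This sum is orthogonal and $\eta(e,e)=1/N$. By orthogonality of characters, (3) identifies $A$ isometrically with the span of the $e_C$.

Put $a\circ b=(a\star b)/t$. This is a product on $A$ with unit $e$. We write $Q^\alpha=e^{\alpha\cdot\tau}$ for $\tau\in\mathfrak h$, and $\partial_a$ for the derivative in $\tau$ along $a$. By [BG], for $a,b,c\in\mathfrak h$,
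$$\eta(a\circ b,c)=\sum_{\alpha>0}(\alpha\cdot a)(\alpha\cdot b)(\alpha\cdot c)\frac{1+Q^\alpha}{1-Q^\alpha}.\tag{4}$$
Fix $\tau_0$ with $e^{\alpha\cdot\tau_0}=e^{2\pi i\dim\alpha/N}$. The substitution in Theorem 2 is $\tau=\tau_0+x$.

**Descendants.** Double brackets denote the sum over curve classes on $Y$, or over insertions of $x$ on $X$, including unstable terms. Define $S$ by $\eta(Sa,b)=\langle\!\langle a/(z-\psi),b\rangle\!\rangle_0$. As an operator on $A$, it depends on $t$ and $z$ only through $s=t/z$. It satisfies $S(-s)^*S(s)=1$ and
$$\partial_aS^X=s\,a\circ S^X,\quad S^X|_{x=0}=1;\qquad \partial_aS^Y=s\big(a\circ S^Y-S^Y(a\circ)|_{Q=0}\big),\quad S^Y|_{Q=0}=1.\tag{5}$$
The descendant–ancestor relation [KM] is
$$\Big\langle\!\!\Big\langle\Lambda(w)\prod_j\frac{a_j}{z_j-\psi_j}\Big\rangle\!\!\Big\rangle_g=\int_{\overline{\mathcal M}_{g,n}}\frac{\Lambda(w)\,\Omega_{g,n}(\otimes_j S(t/z_j)a_j)}{\prod_j(z_j-\psi_j)}.\tag{6}$$
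It also holds for $(g,n)=(0,1),(0,2)$, with the unstable conventions above.

**$R$-matrices.** By Givental and Teleman [Gi, Te], a semisimple cohomological field theory with unit is obtained from its Frobenius algebra by the action of a unique symplectic matrix $R=1+O(z)$. The matrix $R$ can be read off from the classes on smooth curves of large genus, so it is compatible with changes of coefficient ring.

Here $R$ is a series in $1/s$. Let $v_l$ be the idempotents, rescaled to have norm one, and write $a\circ v_l=a_lv_l$. Then
$$\partial_a(Rv_l)=s(a\circ{}-a_l)Rv_l.\tag{7}$$
Let
$$\mathsf B(y,\theta)=\exp\sum_{n\ge1}\frac{(-1)^nB_{n+1}(\theta)}{n(n+1)y^n},\qquad \mathsf B(y)=\mathsf B(y,0).$$
This is the asymptotic series of $\sqrt{2\pi}\,y^{y+\theta-1/2}e^{-y}/(y+\theta-1)!$. By Mumford's formula, $\mathbb C^2$ with weights $w_1,w_2$ has $R=\mathsf B(w_1/z)\mathsf B(w_2/z)$. By Tseng's orbifold Riemann–Roch theorem [Ts], the theory of $X$ at $x=0$ has Frobenius algebra $Z(\mathbb C\Gamma)$, with the $e_C$ as class sums, and
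$$R^Xe_C=\mathsf B(s,\theta_C)\,\mathsf B(s,1-\theta_C)\,e_C.\tag{8}$$

## 3. The quantum product near the orbifold point

The form $(\alpha,\beta)=N^{-1}\sum_{g\in\Gamma}(2-\chi_V)\chi_\alpha\bar\chi_\beta$ makes $R(\Gamma)$ an affine root lattice. Its simple roots are the irreducible representations, and its real roots are all the lifts of elements of $\Delta$. Each real root is plus or minus a nonzero representation, so $Q^\alpha\ne1$ at $\tau_0$ for all $\alpha\in\Delta$.

The next lemma is a character-theoretic form of the classical division into regular and non-regular roots [DR].

**Lemma 4.**

*(a) The real roots with $\chi(-1)\ne0$ are $\pm\rho\otimes(S^nV+S^{n-1}V)$, for $\rho$ irreducible and $n\ge0$, where $S^{-1}V=0$. Each occurs once.*

*(b) The classes (1) form a base of $\Delta$. The roots in $\Delta$ with $\chi(-1)=0$ are*
$$\operatorname{Ind}_{H_k}^\Gamma\Big((1+\xi_k)\sum_{l=j}^{j+m-1}\xi_k^{2l}\Big),\qquad j\in\mathbb Z/a_k,\quad 1\le m<a_k.$$
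*Each occurs once.*

*Proof.* (a) Write $\beta=\beta_++\beta_-$ according to the action of $-1$. Let $c_\pm$ be the product of the commuting reflections in the irreducibles of parity $\pm$. It replaces $\beta_\pm$ by $V\otimes\beta_\mp-\beta_\pm$, and so changes the sign of $\chi_\beta(-1)$.

Suppose $\beta$ is positive and $\chi_\beta(-1)\neq0$. Exactly one of $c_\pm$ lowers its dimension, and the result is positive unless $\beta$ is irreducible. Thus $\beta$ arises in a unique way from an irreducible $\rho$ by alternating dimension-raising steps. By the Clebsch–Gordan rule, $n$ steps give $\rho\otimes(S^nV+S^{n-1}V)$.

(b) Define $\alpha_{kj}$ by (1) for all $j\in\mathbb Z/a_k$. Their sum over $j$ is the regular representation. With $\xi=\xi_k(h)$, Frobenius reciprocity gives
$$(\alpha_{kj},\beta)=\frac1{2a_k}\sum_{h\in H_k}(2-\xi-\xi^{-1})(1+\xi)\xi^{-2j}\,\bar\chi_\beta(h).$$
The terms $h=\pm1$ vanish. For $\beta=\alpha_0$ the result is $\delta_{j0}-\delta_{j1}$.

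For $\beta=\alpha_{k'j'}$, the value $\chi_\beta(h)$ is a sum over the eigenlines of $h$ lying in the $k'$-th orbit. The line with eigenvalue $\xi$ contributes
$$\frac{\delta_{kk'}}{2a_k}\sum_h(2-\xi^2-\xi^{-2})\xi^{2(j'-j)}.$$
The other line contributes a sum that is odd under $h\mapsto-h$, hence zero.

The Gram matrix of (1) is therefore the Cartan matrix of $\Delta$, so (1) is a base. For any $\alpha$, the number $\chi_\alpha(-1)$ is its coefficient of $\alpha_0$. The roots on which it vanishes are those of the three type A arms, as listed. ∎

Put $\iota=e_{-1}$. Define operators on $A$ by $Ke_C=e_{-C}$ and $\Theta e_C=\theta_Ce_C$. Then $K^2=1$ and $K\Theta=(\frac12-\Theta)K$. In this section and the next, $x$ denotes the single coordinate $x_{-1}$. Let $M(x)$ be the operator $\iota\circ{}$ at $\tau_0+x\iota$.

**Proposition 5.** *At $\tau_0$ the algebra $(A,\circ)$ is $Z(\mathbb C\Gamma)$, with the $e_C$ as class sums. Moreover*
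$$M(0)=K,\quad M'(0)=-2\Theta,\quad M''(0)=2\Theta(1-2\Theta)K,\quad M(x)\iota=e-2\tan(x/2)\,\iota.$$

*Proof.* Take nontrivial classes $C_1,C_2,C_3$, with angles $\theta_l$ and centralizer orders $\zeta_l$. By (3) and (4),
$$\eta(e_{C_1}\circ e_{C_2},e_{C_3})=\frac1{2\zeta_1\zeta_2\zeta_3}\sum_{\alpha\in\Delta}\cot\frac{\pi\dim\alpha+x\chi_\alpha(-1)}N\prod_l2\sin(\pi\theta_l)\chi_\alpha(C_l).$$
Write this as $\Sigma_1+\Sigma_0$, according as $\chi_\alpha(-1)$ is nonzero or zero.

*The sum $\Sigma_1$.* The expansion $\pi\cot\pi y=\sum_m(y+m)^{-1}$, summed symmetrically, turns $\Sigma_1$ into a sum over real roots. The root in Lemma 4(a) has character $\chi_\rho\sin((2n+1)\pi\theta)/\sin\pi\theta$. Writing $\varepsilon_\rho=\pm1$ for the parity of $\rho$, we obtain
$$\Sigma_1=\frac{8N}{\pi\zeta_1\zeta_2\zeta_3}\sum_\rho\frac{\prod_l\chi_\rho(C_l)}{\dim\rho}\sum_{n\ge0}\frac{\prod_l\sin((2n+1)\pi\theta_l)}{2n+1+(-1)^n\varepsilon_\rho x/\pi}.\tag{9}$$
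Let $\mathsf n$ be the number of triples $g_l\in C_l$ with $g_1g_2g_3=1$. We must show $\Sigma_1+\Sigma_0=\mathsf n/N$ at $x=0$.

Put $\mathrm{sg}(y)=\operatorname{sign}(\sin\pi y)=\frac4\pi\sum_n\frac{\sin((2n+1)\pi y)}{2n+1}$. Frobenius's formula for $\mathsf n$ and the product-to-sum formula give $\Sigma_1=\kappa\,\mathsf n/(2N)$ at $x=0$, where
$$\kappa=\mathrm{sg}(\theta_1+\theta_2-\theta_3)+\mathrm{sg}(\theta_2+\theta_3-\theta_1)+\mathrm{sg}(\theta_3+\theta_1-\theta_2)-\mathrm{sg}(\theta_1+\theta_2+\theta_3).$$

If $C_1=\{-1\}$, then $\Sigma_0=0$. If also $\mathsf n\ne0$, then $\theta_2+\theta_3=\frac12$ and $\kappa=2$, as required. So assume that all three classes are noncentral. When $\mathsf n\ne0$, the spherical law of cosines leaves three cases:

1. The triangle inequalities and $\sum\theta_l<1$ hold strictly. None of the $\mathsf n$ triples commutes, and $\kappa=2$.
2. One angle is the sum of the other two. All $\mathsf n$ triples commute, and $\kappa=1$.
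3. $\sum\theta_l=1$. All $\mathsf n$ triples commute, and $\kappa=3$.

*The sum $\Sigma_0$.* Write $a=a_k$ and $\xi=\xi_k(h)=e^{2\pi i\varphi}$ with $0<\varphi<1$. The root in Lemma 4(b) satisfies
$$2\sin(\pi\theta_C)\chi(C)=\frac{\zeta_C}{2a}\sum_{h\in H_k\cap C}-ie^{-\pi i\varphi}\xi^{2j}(\xi^{2m}-1).$$
In a product of three such sums, summation over $j$ forces $h_1h_2h_3=\pm1$. In that case $\prod_l(e^{4\pi im\varphi_l}-1)=2i\sum_l\sin(4\pi m\varphi_l)$. Now use Eisenstein's identity
$$\sum_{m=1}^{a-1}\sin(2\pi my)\cot(\pi m/a)=a(1-2\{y\}),\qquad y\in\tfrac1a\mathbb Z\setminus\mathbb Z.$$
It gives
$$\Sigma_0=\sum_k\frac1{8a_k}\sum_{\substack{h_l\in H_k\cap C_l\\h_1h_2h_3=\pm1}}\mathsf w,\qquad \mathsf w=-e^{-\pi i\sum\varphi_l}\Big(3-2\sum_l\{2\varphi_l\}\Big).$$
Average over the $N/(2a_k)$ lines in each orbit. Each commuting triple then occurs for its two eigenlines, with complex conjugate values of $\mathsf w$. Hence $\Sigma_0=\frac1{2N}\sum\operatorname{Re}\mathsf w$, summed over commuting triples with product $\pm1$.

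For product $-1$, the value $\mathsf w$ is imaginary. For product $1$, choose the eigenline with $\sum\varphi_l=1$. Then $\mathsf w=1$ in case 2 and $\mathsf w=-1$ in case 3. Thus $\Sigma_1+\Sigma_0=\mathsf n/N$ in every case.

*The operator $M$.* For $C_1=\{-1\}$, formula (9) reads
$$\eta(Me_{C_2},e_{C_3})=\frac8{\pi\zeta_2\zeta_3}\sum_\rho\chi_\rho(C_2)\chi_\rho(C_3)\sum_{n\ge0}\frac{\sin((2n+1)\pi\theta_2)\sin((2n+1)\pi\theta_3)}{(-1)^n\varepsilon_\rho(2n+1)+x/\pi}.$$
By orthogonality, the first derivative at $0$ vanishes unless $C_3^{-1}=C_2$, and the second vanishes unless $C_3^{-1}=-C_2$. Their values follow from the Fourier series
$$\sum_n\frac{\sin^2((2n+1)\pi\theta)}{(2n+1)^2}=\frac{\pi^2\theta}4,\qquad\sum_n\frac{\sin(2(2n+1)\pi\theta)}{(2n+1)^3}=\frac{\pi^3\theta(1-2\theta)}4\qquad(0\le\theta\le\tfrac12).$$
Matrix entries involving $e$ are constant, in agreement with the stated formulas.

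Finally take $C_2=\{-1\}$. Summing separately over each parity of $\rho$ shows that only $C_3=\{-1\}$ contributes. The identity $\sum_{m\text{ odd}}(m+x/\pi)^{-1}=-\frac\pi2\tan\frac x2$ then gives $M\iota$. ∎

## 4. The shift operator

For a fixed component $F\subset Y$, let $w_F(\tau)\hbar$ be the restriction of $\tau$ to a point of $F$. Put
$$\omega=\frac N4\Big(E_0+\sum_{k,j}(1-j/a_k)E_{kj}\Big),$$
so that $\omega\cdot E_0=-1$ and $\omega\cdot E_{kj}=0$. Then $e^{-w_F(\tau)}$ equals $Q^\omega$ for $F=E_0$, and $Q^\omega\prod_{l\le j}Q_{kl}^l$ for $F=o_{kj}$.

Define a localized class $\Xi_d$ by
$$\Xi_d|_F=e^{-dw_F(\tau)}\prod_{r}\frac{\prod_{c<dm}(r+cz)}{\prod_{c<0}(r+cz)}.\tag{10}$$
Here $r$ runs over the equivariant Chern roots of the normal bundle of $F$, the weight of $r$ is $m\hbar$, and $c$ runs over integers. With $S=S^Y$, put
$$\mathbb S=S\,\Xi_1\,e^{(z/2)\partial_t}S^{-1},\qquad\text{so that}\qquad\mathbb S^d=S\,\Xi_d\,e^{(dz/2)\partial_t}S^{-1}.\tag{11}$$
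The shift of $t$ acts on restrictions to the fixed locus.

We use the intertwining theorem [Ir, §3.3], with the sign of $z$ reversed. It states that the matrix elements of $Q^{-\omega}\mathbb S$ are the generating series of equivariant two-point counts of sections of the $Y$-bundle over $\mathbb P^1$ associated with the generating cocharacter of $T/\{\pm1\}$. In particular, $\mathbb S$ is defined without localization. It also commutes with $z\partial_a-a\star{}$.

The moduli spaces of sections are proper here. Indeed, a homogeneous function of positive degree on $Y$ restricts along a section to a section of a negative line bundle, and therefore vanishes. Hence $\eta(\mathbb Sa,b)$ is polynomial in $t$ and $z$ for all $a,b\in H_T^*(Y)$.

**Lemma 6.** *On $A$-valued functions of $s$, one has $\mathbb Sf=z\,\mathcal D(s)f(s+\frac12)$. Here $\mathcal D(s)=sU+W$, with $U,W$ independent of $s$, and:*

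*(a) $Ue=\sigma$ and $We=\sigma/2$, where $\sigma=\mathbb S1\in\mathfrak h$.*

*(b) $U=\sigma\circ{}$, and*
$$\partial_aU=[a\circ,W]-\tfrac12U(a\circ),\qquad \partial_aW=-\tfrac12W(a\circ).\tag{12}$$

*(c) $Q^{-\omega}\mathcal D$ is rational in $Q$, with poles only along the hypersurfaces $Q^\alpha=1$.*

*(d) At $Q_0=0$, the coefficient of $E_0$ in $Q^{-\omega}\sigma$ is $1$.*

*Proof.* By (11), $\mathbb S$ is homogeneous of complex degree one. The coefficient of $1$ in $\mathbb Sa$ is $Nt^2\eta(\mathbb Sa,1)$, which is divisible by $t^2$. Thus $\mathbb S1\in\mathfrak h$ and $\mathbb S\mathfrak h\subset tA+z\mathfrak h$. Also $\mathbb Se=(t+z/2)\mathbb S1$. This proves the first assertion and (a).

Commutation with the connection gives
$$\partial_a\mathcal D=s\,(a\circ)\mathcal D-(s+\tfrac12)\mathcal D(a\circ).\tag{13}$$
The coefficient of $s^2$ says that $U$ commutes with all multiplications, so $U=\sigma\circ{}$. The remaining coefficients are (12).

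By (4), equation (13) is an integrable system with logarithmic singularities. For each $s$, its formal solution therefore converges and continues analytically. Let $\mathsf T$ be continuation around a meridian of a hypersurface $Q^\alpha=1$, reached along any path.

The residue of the connection form there has rank one, with nonzero eigenvalue $4s$. So for $4s\notin\mathbb Z$, the operator $\mathsf T$ acts diagonalizably on the solutions of (13), with eigenvalues $1$ and $e^{\pm8\pi is}$.

Choose a nonzero polynomial $f$ such that $f(\mathsf T)$ kills $\mathcal D(0)$ and $\mathcal D(1)$. By linearity in $s$, it kills every $\mathcal D(s)$. For generic $s$ we have $f(e^{\pm8\pi is})\ne0$, so $\mathsf T$ fixes $\mathcal D(s)$. Hence it fixes $U$ and $W$.

Since $Q^{-\omega}\mathcal D$ is holomorphic at $Q=0$, it also has no monodromy or poles along the coordinate hyperplanes. It is single-valued and of moderate growth, hence rational. This proves (c).

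At $Q_0=0$, the image of $S-1$ is supported on the three chains. Restricting (11) to a general point of $E_0$ gives $Q^{-\omega}\sigma|_{\rm pt}=\hbar$, which is (d). ∎

For the base (1), normalize $\tau_0$ by $\alpha_0\cdot\tau_0=2\pi i/N$ and $\alpha_{kj}\cdot\tau_0=2\pi i/a_k$. Then $\omega\cdot\tau_0=2\pi i(N-1)/4$, and $\iota=-2i\omega/N$ by (3). So under the substitution of Theorem 1,
$$Q^\omega=-ie^{ix_{-1}/2}.\tag{14}$$

**Proposition 7.** *At $\tau_0$, we have $\mathcal D(s)=c\,(s+\Theta)K$ for a constant $c\ne0$. For the base (1), $c=1$.*

*Proof.* Work on the line $\tau_0+x\iota$, and put $b=-2\tan(x/2)$. Then $Me=\iota$, $M\iota=e+b\iota$ and $M^2=1+bM$.

The second equation of (12), applied to $e$, gives $W\iota=-\sigma'$. Applying both equations to $\iota$ then gives
$$\sigma''=\tfrac14\sigma-\tfrac b2\sigma',\qquad(2M-b)\sigma'+(M'+1+\tfrac b2M)\sigma=0.\tag{15}$$
At $x=0$, Proposition 5 turns these into $\sigma''=\sigma/4$ and $\sigma'=-\Theta K\sigma$. Differentiate the second equation of (15) at $0$, using $b'(0)=-1$:
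$$0=(2-6\Theta)\sigma'+2K\sigma''+\big(2\Theta(1-2\Theta)-\tfrac12\big)K\sigma=2\Theta^2K\sigma.$$
The kernel of $\Theta$ is $\mathbb Ce$. Hence $\sigma(0)=c\iota$ for some $c$, and $\sigma'(0)=0$. The first equation of (15) now gives $\sigma(x)=c\sec(x/2)\,\iota$.

At $\tau_0$ we therefore have $U=cK$ and $U'=-2c\Theta$. By (12),
$$[K,W]=c(\tfrac12-2\Theta)=[K,c\Theta K].$$
So $W_0=W-c\Theta K$ commutes with $K$.

The algebra is semisimple near $\tau_0$, and $U$ is diagonal in the moving frame $v_l$. Suppose $l\ne m$ and that $v_l,v_m$ have the same $K$-eigenvalue at $\tau_0$. The two eigenvalues of $U$ agree there, so $(\partial_aU)_{lm}=0$. By (12), $(a_l-a_m)W_{lm}=0$ for all $a$, so $W_{lm}=0$. Also $(\Theta K)_{lm}=0$, because $\Theta K-K/4$ anticommutes with $K$.

Thus $W_0$ is diagonal. It kills the unit $e$ by Lemma 6(a), so $W_0=0$. A nonzero solution of (13) cannot vanish at a regular point, so $c\ne0$.

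Now take the base (1) and let $x\to+i\infty$. Then $Q_0\to0$ while $Q_{kj}=e^{2\pi i/a_k}$, so the limit point lies on no hypersurface $Q^\alpha=1$. By (14),
$$Q^{-\omega}\sigma\longrightarrow2ic\,\iota=4c\,\omega/N.$$
The coefficient of $E_0$ is $c$. Lemma 6(c,d) gives $c=1$. ∎

## 5. Proof of Theorem 2

Work over $\Bbbk=\mathbb C((Q_0^{1/4}))[[Q_{kj}]]$. Modulo the $Q_{kj}$, localization splits $\Omega^Y$ into the theories of the tangent planes at the isolated fixed points and the theory of $T^*\mathbb P^1$.

On the last summand, $E_0\circ{}$ has the distinct eigenvalues $2(1\pm\sqrt{Q_0})/(1\mp\sqrt{Q_0})$. So $\Omega^Y$ is semisimple over $\Bbbk$. Its normalized idempotents are $v_\pm$, together with one $v_o$ for each isolated fixed point $o$. Let $R$ be its $R$-matrix, and put
$$\gamma(s)=s\,\exp\big((2s+1)\log(1+\tfrac1{2s})-1\big)=s+\tfrac14+\cdots.$$

**Proposition 8.** *The operator $U$ is invertible, and*
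$$\mathcal D(s)R(s+\tfrac12)=\gamma(s)R(s)U.\tag{16}$$

*Proof.* Let $L=R(s)^{-1}\mathcal D(s)R(s+\frac12)$. It is invertible by (11). By (7) and (13), its entries in the frame $v_l$ satisfy
$$\partial_aL_{lm}=\big(sa_l-(s+\tfrac12)a_m\big)L_{lm}.$$
The highest power of $s$ in this equation forces $L_{lm}=0$ for $l\ne m$. Each $L_{ll}$ is a function of $\tau$ times a monic series $\phi_l\in\mathbb C((1/s))$. Since $L=sU+O(1)$, it suffices to prove $\phi_l=\gamma$. Write $\sim$ for equality up to a factor independent of $s$.

*Isolated points.* Let $o=o_{kj}$. Its idempotent already splits off at $Q=0$, so $v_o\in A[[Q]]$. Write $Rv_o=\sum r_ns^{-n}$. We claim $r_n\in A[[Q]]$ for all $n$.

Equation (7) says $\partial_ar_n=(a\circ{}-a_o)r_{n+1}$. For generic $a$, the operator $a\circ{}-a_o$ is invertible on $v_o^\perp$ over $\mathbb C[[Q]]$. By induction, the component of $r_{n+1}$ in $v_o^\perp$ is a power series. The other component satisfies $\partial_a\eta(v_o,r_{n+1})=\eta(\partial_av_o,r_{n+1})$. As $\partial_av_o\in v_o^\perp$, all its derivatives are power series, and hence so is it.

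At $Q=0$, Mumford's formula gives $Rv_o=\mathsf B_o(s)v_o(0)$, where $\mathsf B_o(s)=\mathsf B(-2js)\mathsf B(2(j+1)s)$. Let $\hat u\in\mathbb C[[Q]]$ be the canonical coordinate with its classical part removed, so that $\hat u(0)=0$ and $\partial_a\hat u=a_o-a_o(0)$. Then
$$e^{s\hat u}Rv_o=\mathsf B_o(s)\,S\,v_o(0)\qquad\text{in }A((1/s))[[Q]].$$
Indeed, both sides solve $\partial_af=s(a\circ{}-a_o(0))f$ and have the same constant term, which determines $f$ recursively.

The class $v_o(0)$ is a constant times $t$ times the localized idempotent of $o$. So (11) gives
$$\phi_o\sim\frac{\Xi_1|_o}z\cdot\frac{s+\frac12}s\cdot\frac{\mathsf B_o(s+\frac12)}{\mathsf B_o(s)}.\tag{17}$$
For every integer $m$, Stirling's series satisfies
$$\frac{(y+m-1)!}{(y-1)!}\,\frac{\mathsf B(y+m)}{\mathsf B(y)}=\exp(-m)\,y^m(1+m/y)^{y+m-1/2}.$$
Apply this with $y=2ms$, for $m=-j$ and $m=j+1$. Then (17) gives $\phi_o=\gamma$.

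*The two remaining idempotents.* The automorphism $Q_0^{1/4}\mapsto iQ_0^{1/4}$ exchanges them and fixes $R$ and $Q^{-\omega}\mathcal D$. Hence $\phi_+=\phi_-$.

Taking the trace in (7) shows that $\det R$ is independent of $Q$. To compute it for $T^*\mathbb P^1$, use the two-dimensional torus, with weights $(\epsilon,\hbar-\epsilon)$ and $(-\epsilon,\hbar+\epsilon)$. Evaluating at $Q_0=0$ and using $\mathsf B(y)\mathsf B(-y)=1$ gives $\mathsf B(\frac{\hbar-\epsilon}z)\mathsf B(\frac{\hbar+\epsilon}z)$. For generic $Q_0$ the theory remains semisimple at $\epsilon=0$, so we may specialize. Thus, for $Y$,
$$\det R=\mathsf B(2s)^2\prod_o\mathsf B_o(s).$$

By (5), $\det S=\exp(s f(Q))$ for some series $f$. Since $A$ is spanned by the $v_o(0)$ together with $t$ and the point class on $E_0$, formula (11) gives
$$\det\mathcal D\sim s(s+\tfrac12)\prod_o\frac{\Xi_1|_o}z\cdot\frac{s+\frac12}s.$$
Dividing $\det L$ by the factors (17), we find
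$$\phi_+\phi_-\sim s(s+\tfrac12)\,\mathsf B(2s+1)^2/\mathsf B(2s)^2=\gamma^2.$$
Hence $\phi_\pm=\gamma$. ∎

**Uniqueness.** When $U$ is invertible and diagonalizable, (16) has at most one solution of the form $1+O(1/s)$. If $R_1,R_2$ are solutions, then $\Pi=R_1^{-1}R_2$ satisfies $U\Pi(s+\frac12)=\Pi(s)U$. If $\Pi_ns^{-n}$ is its first nonconstant term, then
$$[U,\Pi_n]=0,\qquad [U,\Pi_{n+1}]=\tfrac n2U\Pi_n.$$
So $U\Pi_n$ lies in both the kernel and the image of $\operatorname{ad}U$, and vanishes.

**Rationality and regularity.** After division by $Q^\omega$, equation (16) is a linear system over $\mathbb C(Q)$. By the preceding argument, finitely many of its equations determine each coefficient of $R$. So these coefficients are rational.

Near $\tau_0$ the product is holomorphic and semisimple. The induction used above for the $r_n$ shows that every coefficient of $R$ is holomorphic there. Givental's graph sum now shows that $\Omega^Y_{g,n}$ is rational and regular at $\tau_0$.

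**Comparison.** By Proposition 7, equation (16) at $\tau_0$ is
$$(s+\Theta)KR(s+\tfrac12)=\gamma(s)R(s)K.$$
The matrix (8) has entries $2\pi s^{2s}\exp(-2s)/\big((s+\theta-1)!\,(s-\theta)!\big)$, expanded asymptotically. It solves this equation, because $K$ exchanges $\theta$ and $\frac12-\theta$. By uniqueness, $R(\tau_0)=R^X$.

Together with Proposition 5, this gives $\Omega^Y|_{\tau_0}=\Omega^X|_{x=0}$. Finally, the divisor equation $\partial_a\Omega^Y_{g,n}=\pi_*\Omega^Y_{g,n+1}(\dots,a)$ identifies the Taylor series at $\tau_0$ with the shift by $x$. ∎

## 6. Proof of Theorem 1

Use the base (1). Put $\mathcal D_d(s)=\mathcal D(s)\mathcal D(s+\frac12)\cdots\mathcal D(s+\frac{d-1}2)$. By (5), (13) and Theorem 2,
$$\mathcal D_d(s)|_{\tau_0+x}=S^X(s)\;\mathcal D_d(s)|_{\tau_0}\;S^X(s+\tfrac d2)^{-1}.\tag{18}$$

### Step 1: transfer to the resolution

Proposition 7 and the relation $K\Theta=(\frac12-\Theta)K$ give
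$$\mathcal D_d(-\tfrac d2)|_{\tau_0}\,e_{(-1)^dC}=(-1)^{\lfloor d/2\rfloor}\,d\cdot d!\,D_d(C)\,e_C .$$
Set $t=-\frac12$ and $\mathbf h_d=-i(-1)^{\lfloor d/2\rfloor}\sum_Cp_{d,(-1)^dC}\,e_C$. Since $S^X(0)=1$, equations (6) and (18) and Theorem 2 show that $\log\mathcal V$ is the value at $\tau_0+x$ of
$$\sum_{g\ge0,\,n\ge1}\frac{u^{2g-2}}{n!}\int_{\overline{\mathcal M}_{g,n}}\Lambda(1)\,\Omega^Y_{g,n}\Big(\bigotimes_{j=1}^n\sum_d\frac{iu\,\mathcal D_d(-\frac d2)\mathbf h_d}{d\cdot d!\,(1/d-\psi_j)}\Big).\tag{19}$$
Each coefficient of (19) is a power of $Q^\omega$ times a rational function regular at $\tau_0$. It remains to expand (19) at $Q=0$.

For an equivariant divisor class $h$, put
$$I_d(h)=\frac{z^{-d}Q^{-d\omega}}{d\cdot d!}\,\Xi_d\,e^{(dz/2)\partial_t}h.$$
By (11), $SI_d(h)$ is a scalar multiple of $\mathbb S^dSh$. In that expression $S$ is evaluated at the shifted weight $t'=t+dz/2$, which vanishes at $z=1/d$. By (5), $S$ is regular and equal to $1$ at $t'=0$. Thus $SI_d(h)$ is regular at $z=1/d$, with value $Q^{-d\omega}\mathcal D_d(-\frac d2)h/(d\cdot d!)$.

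By (6), the series (19) is therefore the limit as $z_d\to1/d$ of the connected descendant series of $Y\times\mathbb C$ with one or more insertions of
$$iu\sum_d\frac{Q^{d\omega}I_d(\mathbf h_d)|_{z=z_d}}{z_d-\psi}.\tag{20}$$

The surface $Y$ is the minimal resolution of $T^*\mathbb P(V)/\Gamma$. It is fibred over $\mathbb P(V)/\Gamma=\mathbb P^1$, with section $E_0$, and is a line bundle away from three points. The $k$-th special fibre is the chain $E_{k1},\dots,E_{k,a_k-1}$ followed by an affine line $E_{k,a_k}$.

For $h=\sum_{j=1}^{a_k}c_jE_{kj}$, put $h_j=c_{j+1}-c_j$ for $0\le j<a_k$, with $c_0=0$. Then $h\cdot E_0=h_0$ and $h\cdot E_{kj}=h_j-h_{j-1}$.

Lemma 6(a) gives $\mathcal D(-\frac12)e=0$, so (19) depends only on the intersection numbers of $\mathbf h_d$. These are $\alpha\cdot\mathbf h_d=(-1)^{\lfloor d/2\rfloor}[\alpha,\tilde p_d]$. We may thus replace $\mathbf h_d$ by a sum of three classes $h$, one on each special fibre, with
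$$h_j=(-1)^{\lfloor d/2\rfloor}b_d^{kj}.\tag{21}$$
Each $I_d(h)$ is a combination of classes of fixed points in that fibre, with coefficients depending only on that fibre.

### Step 2: one special fibre

Let $Y_k$ be the analogous surface with only the $k$-th special fibre and a section of self-intersection $-2$. It is the toric $A_{a_k}$ resolution. Its fixed points are $o_{-1},o_0\in E_0$ and $o_1,\dots,o_{a_k-1}$, with $o_0$ on the special fibre. With an extra equivariant parameter $\epsilon$, the weights of $Y_k\times\mathbb C$ at $o_j$ are $(f_j,-1-f_j,1)$, where $f_j=j+\epsilon$.

We use the topological vertex [LLLZ, MOOP], summed over a strip [IK]; see also [Ro, §4]. It gives the following statement.

> Put $N_d(f)=\frac1{d!}\prod_{l=1}^{d-1}(df+l)$, and let $Q_{[j,j']}$ be the Novikov monomial of the chain from $o_j$ to $o_{j'}$. The disconnected series of $Y_k\times\mathbb C$ with insertions $iu\sum_{j,d}p_d^jN_d(f_j)[o_j]/(1/d-\psi)$, omitting unmarked constant components, is
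> $$Z^{\rm cl}\sum_\nu\prod_jq^{-f_jc(\nu_j)}s_{\nu_j}(q^\varrho)s_{\nu_j}(p^j)\prod_{j<j'}G(Q_{[j,j']};\nu_j^t,\nu_{j'}),\tag{22}$$
> where $Z^{\rm cl}=\prod_{j<j'}\prod_{l,m\ge1}(1-Q_{[j,j']}q^{l+m-1})^{-1}$.

Iritani's theorem applies to $Y_k$ with the parameter $\epsilon$, and its shift operator is polynomial in all equivariant parameters. The recursion for $S$ shows that $S$ is regular at $t'=\epsilon=0$. So $SI_d(h)$ is jointly regular at $(z,\epsilon)=(1/d,0)$. We may therefore compute the limit by first setting $z=1/d$ and then letting $\epsilon\to0$.

At $z=1/d$, the shifted class $h$ restricts to $\epsilon h_j$ at $o_j$ for $j\ge0$, and to zero at $o_{-1}$. The product in (10) at $o_j$ telescopes to $(-1)^{(j+1)d}\epsilon^{-1}\prod_{m=0}^d(f_j+m/d)$. Since $[o_j]|_{o_j}=-f_j(f_j+1)$, we get
$$I_d(h)=-\sum_{j\ge0}\Big((-1)^{j+1}\prod_{l\le j}Q_{kl}^l\Big)^dh_j\,N_d(f_j)[o_j].$$
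By (14), (21) and $(-1)^{\lfloor d/2\rfloor}i^d=i^{d^2}$, the part of (20) on this fibre corresponds exactly to the power sums $p^j=p^{kj}$ of (2).

Now add the insertion
$$iu\sum_d\frac{p_d\,[\mathrm{pt}]}{d\,(1/d-\psi)}\tag{23}$$
at $o_{-1}$, with new variables $p_d$. The same regularity holds, because $[o_{-1}]$ is a unit multiple of $I_d$ of the fibre through $o_{-1}$. In (22) this means $p^{-1}_d=(-1)^{d-1}p_d$.

Put $\mu=\nu_{-1}^t$. At $\epsilon=0$, the factor of (22) at $j=-1$ is $s_\mu(q^\varrho)s_\mu(p)$. By Cauchy's identity, the pairs $(-1,j')$, including their factors in $Z^{\rm cl}$, contribute $\sum_\lambda Q_0^{|\lambda|}s_\lambda(q^{\varrho-\mu})s_\lambda(X_k)$.

Use the symmetry $s_\mu(q^\varrho)s_\lambda(q^{\varrho-\mu})=s_\lambda(q^\varrho)s_\mu(q^{\varrho-\lambda})$ and sum over $\mu$. The series for $Y_k$ becomes
$$\sum_\lambda Q_0^{|\lambda|}s_\lambda(q^\varrho)^2\,\mathcal E_\lambda(p)\,\mathcal A_k(\lambda),\tag{24}$$
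where
$$\mathcal E_\lambda(p)=\exp\sum_d\frac{p_d}d\sum_lq^{d(\varrho_l-\lambda_l)},\qquad\mathcal A_k(\lambda)=Z_k^{\rm cl}\sum_{(\nu_{kj})_j}P_{k,\nu}\frac{s_\lambda(X_k)}{s_\lambda(q^\varrho)}\prod_js_{\nu_{kj}}(p^{kj}).$$
Here $Z^{\rm cl}_k$ is the part of $Z^{\rm cl}$ with $j\geq0$. For $T^*\mathbb P^1$, which has no special fibre, (24) holds with $\mathcal A_k=1$.

### Step 3: gluing

Degenerate the base to a comb, with each special fibre, and each point carrying an insertion (23), on its own tail. Give the section self-intersection $0$ on the tails and $-2$ on the backbone. The fibres over the nodes are copies of $\mathbb C^2$ with weights $(-1,1)$.

Fix the degree $m$ over the base. By the degeneration formula [Li] and the TQFT of local curves [BP], each tail defines an element of a commutative algebra $\mathsf H_m$ over $\mathbb C((u))$. The dimension of $\mathsf H_m$ is the number of partitions of $m$. The invariant of the whole threefold is a fixed linear functional $\operatorname{tr}$, the level $(-2,0)$ cap, applied to the product of the tail elements.

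Let $v(p)$ be the element given by (23). All points of $E_0$ are equivariantly cohomologous, and $\mathcal E_\lambda(p+p')=\mathcal E_\lambda(p)\mathcal E_\lambda(p')$. So (24) for $T^*\mathbb P^1$ gives, for any number of factors,
$$\operatorname{tr}\big(v(p)v(p')\cdots\big)=\sum_{|\lambda|=m}s_\lambda(q^\varrho)^2\,\mathcal E_\lambda(p)\mathcal E_\lambda(p')\cdots.$$
The $\mathcal E_\lambda$ are distinct exponentials, hence linearly independent.

With two factors, this pairing has rank $\dim\mathsf H_m$. So the coefficients of $v(p)$ span $\mathsf H_m$, the trace pairing is nondegenerate, and $v(p)=\sum\mathcal E_\lambda(p)1_\lambda$ for a basis $1_\lambda$. With three factors, we see that the $1_\lambda$ are orthogonal idempotents of trace $s_\lambda(q^\varrho)^2$.

Now (24) for $Y_k$ shows that the element of the $k$-th tail has a limit as $z_d\to1/d$, equal to $\sum_\lambda\mathcal A_k(\lambda)1_\lambda$. The disconnected series for $Y$ is therefore
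$$\sum_\lambda Q_0^{|\lambda|}s_\lambda(q^\varrho)^2\mathcal A_1(\lambda)\mathcal A_2(\lambda)\mathcal A_3(\lambda).$$
Dividing by its value at $p_{d,C}=0$ removes the unmarked components and gives the exponential of (19). The quotient is the right side of Theorem 1. ∎

## 7. Local gerbes

*Proof of Theorem 3.* Localize on $\mathcal X$ and $\mathcal Y$ with respect to $T$ and a rotation of $\mathbb P^1$ of weight $w$. The scaling weights of the fibres over $0$ and $\infty$ are $t$ and $t+w$.

Both answers are sums over the same bipartite graphs. A vertex contributes the descendant series of the fibre, twisted by $\Lambda(\pm w)/(\pm w)$. For an edge of degree $d$, put $z=w/d$. The edge inserts $1/(\pm z-\psi)$ at its two ends, together with the bivector
$$\frac{(-1)^{d-1}w^2}{d\,(d!)^2z^{2d}}\sum_a\Xi(\phi_a)\otimes\phi^a.\tag{25}$$
Here $\phi_a,\phi^a$ are dual bases of $A$ at $\infty$. On fixed loci, $\Xi$ is multiplication by the Euler class at $0$ of the vertical normal bundle, divided by the Euler class of $H^0-H^1$ of its pullback to the edge.

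On $\mathcal Y$, an edge covers the section through a point of a fixed component $F$. A normal direction of weight $m\hbar$ pulls back to a line bundle of degree $-2dm$, and $\hat\tau$ has degree $-2d\,w_F(\tau)$ on the edge. Including the weight $e^{\hat\tau\cdot\beta}$, we get $\Xi=\Xi_{2d}$ by (10).

On $\mathcal X$, take an edge with monodromy $C\neq1$. The weights of $H^1$ are $t+(c+\theta_C)z$ and $t+(c+1-\theta_C)z$, for $0\le c<d$. Hence, by Proposition 7,
$$\Xi e_C=z^{2d}\prod_{c=0}^{d-1}(s+c+\theta_C)(s+c+1-\theta_C)\,e_C=z^{2d}\,\mathcal D_{2d}(s)|_{\tau_0}e_C.$$
The same formula holds for $C=1$. There the multiplier is $\prod_{c=0}^{d-1}(t+cz)^2$, and the class $e$ at $\infty$ is $(t+dz)\cdot1$.

Here we used $c=1$, so the comparison is made first for the base (1). It depends only on $c^2$, and we now check that $c^2=1$ for every base.

Near a general point of a wall $y=\alpha\cdot\tau=0$, and for generic $s$, the connection has a fundamental solution $G_s(\tau)y^{4s\mathsf P}$. Here $\mathsf P$ is the orthogonal projection onto $\alpha$. The holomorphic matrix $G_s$ can be chosen equivariant under the reflection in $\alpha$, since (4) is Weyl invariant. As $\mathcal D$ is single-valued, it equals $G_s\,\mathsf C\,y^{-2\mathsf P}G_{s+1/2}^{-1}$ for a constant matrix $\mathsf C$ commuting with $\mathsf P$. So $\mathcal D$ is equivariant under the reflection.

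Thus $\mathcal D$ is Weyl equivariant. It is also equivariant under diagram automorphisms, which lift to $Y$. Finally, changing the lift $\tau_0$ multiplies $\mathcal D$ by $\pm1$, because $2\omega$ lies in the root lattice. Hence $c^2=1$ for every base.

Apply (6) at each vertex and use $S(-s)^*=S(s)^{-1}$. Each $\Xi$ is replaced by $S(s)\,\Xi\,S(s+d)^{-1}$. This equals $z^{2d}\mathcal D_{2d}(s)$, by (11) on $\mathcal Y$ and by (18) on $\mathcal X$.

Both potentials are thus the same finite graph sum in $\Omega$ and $\mathcal D$. Theorem 2 and Lemma 6(c) give rationality, regularity and equality.

For the last formula, set $t=-\frac12$ and $w=1$ on $\mathcal X$. Then (25) becomes
$$-\sum_Cd\,\zeta_C\,D_d(C)^2\,e_C\otimes e_{C^{-1}}.$$
The weights at $\infty$ are the negatives of those at $0$. By homogeneity this contributes one more sign for each edge. Summing over disconnected graphs gives the stated formula, since $\zeta_\mu=|\operatorname{Aut}\mu|\prod_{(d,C)\in\mu}d\,\zeta_C$. ∎

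**Corollary 9.** *Let $\mathcal Z$ be a projective Calabi–Yau 3-orbifold with $H^1(\mathcal O_{\mathcal Z})=0$, whose stacky locus is a $\Gamma$-gerbe over a smooth rational curve $B$. Assume that every effective curve of class $d[B]$, $d\ge1$, is supported on $B$. Then the GW/DT correspondence holds for $\mathcal Z$ in these classes, in the following sense.*

*Write the reduced multi-regular DT series of class $d[B]$ as a rational function in the variables of the crepant resolution, using the McKay identification of [BCR]. Set the box-counting variable equal to $-e^{iu}$, expand in $u$, and substitute as in Theorem 3. The result is the coefficient of $v^d$ in the partition function of Theorem 3, which is the disconnected GW series of $\mathcal Z$ in class $d[B]$.*

*Proof.* The normal bundle of the gerbe is $\mathcal X$. Deformation to the normal cone is simultaneously resolved, and the relevant curves stay in a proper family. So in these classes $\mathcal Z$ and its resolution $\widetilde Z$ have the same GW invariants as $\mathcal X$ and $\mathcal Y$.

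By [BCR] and [BS], the reduced multi-regular DT series of $\mathcal Z$ equals, class by class and as a rational function, the stable pair series of $\widetilde Z$ divided by its exceptional part. By Pardon's theorem [Pa], the substitution $-e^{iu}$ turns this quotient into the corresponding quotient of GW partition functions. Theorem 3 finishes the proof. ∎

## References

- [BCR] S. Beentjes, J. Calabrese, J. Rennemo, *A proof of the Donaldson–Thomas crepant resolution conjecture*, arXiv:1810.06581.
- [BG] J. Bryan, A. Gholampour, *Root systems and the quantum cohomology of ADE resolutions*, Algebra Number Theory 2 (2008).
- [BM] A. Brini, J. Ma, *Integral and higher-genus quantum McKay correspondence in type D*, arXiv:2610.22359.
- [BMO] A. Braverman, D. Maulik, A. Okounkov, *Quantum cohomology of the Springer resolution*, Adv. Math. 227 (2011).
- [BP] J. Bryan, R. Pandharipande, *The local Gromov–Witten theory of curves*, arXiv:math/0411037.
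- [BrCR] A. Brini, R. Cavalieri, D. Ross, *Crepant resolutions and open strings*, arXiv:1309.4438.
- [BS] J. Bryan, D. Steinberg, *Curve-counting invariants for crepant resolutions*, arXiv:1208.0884.
- [DFS] D.-E. Diaconescu, B. Florea, N. Saulina, *A vertex formalism for local ruled surfaces*, Comm. Math. Phys. 265 (2006).
- [DR] V. Dlab, C. M. Ringel, *Indecomposable representations of graphs and algebras*, Mem. Amer. Math. Soc. 173 (1976).
- [FLM] B. Fang, Z. Lan, J. Ma, *Involution-equivariant topological recursion and mirror symmetry for the affine binary dihedral Calabi–Yau threefold*, arXiv:2607.07355.
- [Gi] A. Givental, *Semisimple Frobenius structures at higher genus*, Int. Math. Res. Not. (2001).
- [HO] H. Hayashi, K. Ohmori, *5d/6d DE instantons from trivalent gluing of web diagrams*, JHEP (2017).
- [Hu] X. Hu, *The quantum McKay correspondence for singularities of type D*, Adv. Math. (2013).
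- [IK] A. Iqbal, A.-K. Kashani-Poor, *The vertex on a strip*, Adv. Theor. Math. Phys. 10 (2006).
- [Ir] H. Iritani, *Shift operators and toric mirror theorem*, arXiv:1411.6840.
- [KM] M. Kontsevich, Yu. Manin, *Relations between the correlators of the topological sigma-model coupled to gravity*, Comm. Math. Phys. 196 (1998).
- [Li] J. Li, *A degeneration formula of GW-invariants*, J. Differential Geom. 60 (2002).
- [LLLZ] J. Li, C.-C. M. Liu, K. Liu, J. Zhou, *A mathematical theory of the topological vertex*, arXiv:math/0408426.
- [LP] Q. Li, F. Perroni, *Equivariant cohomological crepant resolution conjecture for ADE-orbifolds*, arXiv:2609.17494.
- [MOOP] D. Maulik, A. Oblomkov, A. Okounkov, R. Pandharipande, *Gromov–Witten/Donaldson–Thomas correspondence for toric 3-folds*, Invent. Math. 186 (2011).
- [Pa] J. Pardon, *Universally counting curves in Calabi–Yau threefolds*, arXiv:2308.02948.
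- [Ro] D. Ross, *On the Gromov–Witten/Donaldson–Thomas correspondence and Ruan's conjecture for Calabi–Yau 3-orbifolds*, arXiv:1409.7015.
- [RZ1] D. Ross, Z. Zong, *The gerby Gopakumar–Mariño–Vafa formula*, arXiv:1208.4342.
- [RZ2] D. Ross, Z. Zong, *Cyclic Hodge integrals and loop Schur functions*, arXiv:1401.2217.
- [Te] C. Teleman, *The structure of 2D semi-simple field theories*, Invent. Math. 188 (2012).
- [Ts] H.-H. Tseng, *Orbifold quantum Riemann–Roch, Lefschetz and Serre*, Geom. Topol. 14 (2010).
- [ZZ] Z. Zhou, Z. Zong, *Gromov–Witten theory of $[\mathbb C^2/\mathbb Z_{n+1}]\times\mathbb P^1$*, arXiv:1612.00652.
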